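# Coagulation after gelation: uniqueness and particle limits for all times

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every positive semidefinite coagulation kernel, the Hellinger distance between two solutions of Smoluchowski's equation is non-increasing. Solutions are therefore unique for all times, including after gelation, with no growth or moment assumption. This covers the gelling kernels $(mn)^\alpha$, discrete and continuous masses, and arbitrary mass-dependent diffusion or migration. For $1/2<\alpha<1$ we prove that the Marcus–Lushnikov process converges for all times, with a rate, and we identify the size of its largest particle. By a second method we treat spatial models with asymptotically multiplicative kernels. We prove the random post-gelation limit conjectured by Siegmund-Schultze and Wagner, and show that their induced gelation is a phase transition of infinite order.

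## 1. Introduction and results

Particles of masses $m$ and $n$ merge at rate $K(m,n)$. If $K$ grows fast enough, mass escapes to infinite size in finite time [J, EMP]. This is *gelation*. The standard example is $K=(mn)^\alpha$ with $\alpha>1/2$ [HEZ]. The basic questions are whether the kinetic equation still determines the evolution after that time, and whether the particle system still converges; see the survey [A].

### 1.1 Previous results

**Uniqueness.** Norris [N1] proved uniqueness as long as a suitable second moment remains integrable in time, and gave an example of non-uniqueness. After gelation, uniqueness has been available for kernels with an exact multiplicative structure:

- Smoluchowski's equation with $K=mn$, and a related model with arms [K, NZ];
- Flory's equation, in which the gel absorbs finite particles, for eventually multiplicative, bilinear, or eventually conservative kernels [N2, HP, AIM2].

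The notes [L] record $K=mn$ as the only known case of uniqueness for gelling solutions. With spatial diffusion, the uniqueness theorems of [HR, N3] rest on moment bounds. To my knowledge, post-gelation uniqueness was open for every kernel $(mn)^\alpha$ with $1/2<\alpha<1$, even without space and for monomeric initial data.

**Particle limits.** Without uniqueness, only subsequences are known to converge after gelation [J, N1, FG, W]. This is still so in the recent work [SS]. Fournier and Laurençot [FL] identified the largest particle, along subsequences, for $K\asymp m^\alpha n+mn^\alpha$. For general homogeneous gelling kernels, [AIM1] obtains particles of size $N^b$ for every $b<1$, where $N$ is the total mass.

**Mobile gel.** Siegmund-Schultze and Wagner [SW] studied $K=mn$ on two sites with a constant jump rate. They proved convergence up to the time $t_{\rm gel}$ at which the second moments at both sites blow up. They conjectured three things:

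1. After $t_{\rm gel}$ the limit is a random process driven by the jumps of the giant particles.
2. A gel appears at both sites at time $t_{\rm gel}$.
3. For $K=(mn)^\alpha$ with $1/2<\alpha<1$, the finite particles instead remain deterministic.

They also list the size of the largest particle for general gelling kernels as an open problem. We prove all three conjectures, and solve this last problem for a class of kernels containing $(mn)^\alpha$.

### 1.2 Uniqueness

A *kernel* is a symmetric measurable function $K\ge0$. It is *positive semidefinite* (PSD) if $\sum_{a,b}K(m_a,m_b)z_az_b\ge0$ for all finite families of masses $m_a$ and real numbers $z_a$. Examples are
$$r(m)r(n)\ \ (r\ge0\text{ arbitrary}),\qquad \min(m,n)^a\max(m,n)^b\ \ (a\ge b),\qquad \frac{(mn)^a}{(m+n)^b}\ \ (b\ge0),$$
and all their sums and products.

Positions lie in a standard Borel space $X$ with a σ-finite measure $dx$. A single point gives the classical equation. Masses carry a σ-finite measure $\rho$ on $(0,\infty)$ with $\rho*\rho\ll\rho$, such as Lebesgue measure or counting measure on $\mathbb N$. Write $L^1=L^1(dx\otimes\rho)$. Unmarked integrals are taken against $dx\otimes\rho$.

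The motion is a strongly continuous semigroup $(P_t)$ of positive, integral-preserving operators on $L^1$ which commute with multiplication by bounded functions of $m$. Examples are $P_t=I$, the heat flow $e^{td(m)\Delta}$ with any measurable $d\ge0$, and jumps between finitely many sites.

Put
$$Ku(x,m)=\int K(m,n)u(x,n)\rho(dn),\qquad \mathcal K(u,v)=\int v\,Ku .$$
Let $G(u)(x,\cdot)$ be the $\rho$-density of the image of $\frac12K(m,n)u(x,m)u(x,n)\rho(dm)\rho(dn)$ under $(m,n)\mapsto m+n$. Thus $\int G(u)=\frac12\mathcal K(u,u)$. We consider the equation
$$c_t=P_tc_0+\int_0^tP_{t-s}\big[G(c_s)-(Kc_s+b_s)c_s\big]\,ds. \tag{1}$$
Smoluchowski's equation is the case $b=0$. A rate $b\ge0$ describes absorption by the gel. A *solution* is a measurable path in $L^1_+$ which satisfies (1) and for which $\int(Kc_s+b_s)c_s$ is locally integrable in time.

**Theorem 1.**

(a) *Let $K$ be PSD. Any two solutions $c,\tilde c$ of Smoluchowski's equation satisfy, for all $t\ge0$,*
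$$\int\big(\sqrt{c_t}-\sqrt{\tilde c_t}\big)^2+\frac14\int_0^t\mathcal K(c_s-\tilde c_s,c_s-\tilde c_s)\,ds\ \le\ \int\big(\sqrt{c_0}-\sqrt{\tilde c_0}\big)^2 .$$
*In particular, there is at most one solution for each $c_0\in L^1_+$.*

(b) *Let $X$ be a point and $K(m,n)=K_0(m,n)+\ell(m)n+m\ell(n)$, where $K_0$ is a PSD kernel and $\ell\ge0$. Let $c_0\in L^1_+$ have mass $M=\int mc_0\in(0,\infty)$. Then Flory's equation, that is, (1) with $b_t=\ell(m)(M-\int mc_t)\ge0$, has at most one solution.*

Part (b) includes $K=m^\alpha n+mn^\alpha$ with $0<\alpha<1$. For this kernel the Marcus–Lushnikov processes are tight and all their limit points solve Flory's equation [FG, FL]. So the whole sequence converges.

Two remarks show that the usual notions of solution are covered.

*Remark 1: the integrability condition is automatic.* Suppose only that $c_0\in L^1_+$, that $c\ge0$, and that (1) holds with integrable terms on each set $\{m\le L\}$. Since $\int_{m\le L}G(c)\le\frac12\int_{m\le L}cKc$, integrating (1) gives
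$$\int_{m\le L}c_t+\int_0^t\!\!\int_{m\le L}\big(\tfrac12Kc_s+b_s\big)c_s\,ds\le\int c_0 .$$
Now let $L\to\infty$.

*Remark 2: measure-valued solutions.* Let $X$ be a point, and consider two solutions with values in the finite measures, as in [F, Definition 1]. On $[0,T]$ each is bounded by its initial value plus its total gain term. Both are therefore absolutely continuous with respect to one probability measure $\nu$. Theorem 1 applies with $\rho=\sum_{r\ge1}2^{-r}\nu^{*r}$.

### 1.3 The particle system

From now on masses are integers and $X=S$ is a finite set, both with counting measure. Let $\eta_t(i,m)$ be the number of particles of mass $m$ at site $i$. The total mass is $N$.

Each unordered pair at the same site merges at rate $K(m,n)/N$. A particle of mass $m$ jumps from $i$ to $j\ne i$ at rate $q_{ij}(m)$. We put $q_{ii}=-\sum_{j\ne i}q_{ij}$ and assume $\bar q:=\sup_{i,m}|q_{ii}(m)|<\infty$. The motion in (1) then has generator $Qc(i,m)=\sum_jq_{ji}(m)c(j,m)$. Let $\Lambda_i(t)$ be the largest mass at site $i$.

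One site gives the Marcus–Lushnikov process. The model of [SW], in its rescaled time, is $S=\{0,1\}$, $K=mn$, $q_{01}=q_{10}=\kappa$.

**Theorem 2.** *Let $K$ be PSD with $K(m,m)=o(m^2)$. Start with $N_i$ monomers at site $i$, where $N_i/N\to p_i$. Smoluchowski's equation has unique solutions $c$ and $c^N$ with initial data $p_i1_{m=1}$ and $(N_i/N)1_{m=1}$ respectively.*

(a) *For every $T$, $\ \sup_{t\le T}\|\eta_t/N-c_t\|_{\ell^1}\to0$ in probability.*

(b) *The relative entropy of the law of $\eta_t$ with respect to independent Poisson variables of means $Nc^N_t(i,m)$ is at most*
$$e_N(t):=|S|\big(1+\tfrac12\log N\big)+\frac t2\max_{m\le N}\frac{K(m,m)}m .$$
*For $|f|\le1$ we have $\mathbb E|\langle f,\eta_t/N-c^N_t\rangle|\le3\sqrt{e_N(t)/N}$. For $K=(mn)^\alpha$ with $1/2<\alpha<1$, this is $O(N^{\alpha-1})$.*

(c) *Suppose also that $K(m,n)\ge a\min(m,n)^\gamma$ with $a>0$ and $\gamma>1$. Let $g(t)=1-\sum_{i,m}mc_t(i,m)$ be the lost mass. Then*
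$$\mathbb E\int_0^T\Big|\frac1N\sum_i\Lambda_i(t)-g(t)\Big|\,dt\to0 .$$
*For one site, $\Lambda(t)/N\to g(t)$ in probability at every continuity point of the non-decreasing function $g$.*

For $K=mn$ a giant particle affects the finite ones, and its jumps survive in the limit. Let $\bar{\mathbb N}=\mathbb N\cup\{\infty\}$, and assume:

**(H)** $K(m,n)=mn\,k(m,n)$, where $k$ extends to a continuous, strictly positive function on $\bar{\mathbb N}^2$. The limits $q_{ij}(\infty)=\lim_mq_{ij}(m)$ exist.

Let $\mathcal P$ be the compact space of probability measures on $S\times\bar{\mathbb N}$, with a metric $d$ for weak convergence. For $v\in\mathcal P$ define the gel mass, the site mass and the absorption rates by
$$g_i=v_{i,\infty},\qquad M_i=\sum_{n\le\infty}v_{i,n},\qquad R_{i,m}=\sum_{n\le\infty}k(m,n)v_{i,n}.$$
Convergence in $\mathcal P$ means convergence of all $M_i$ and of all $v_{i,m}$ with $m<\infty$. The *spatial Flory system* is
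$$\begin{aligned}\dot v_{i,m}&=\frac m2\sum_{a+b=m}k(a,b)v_{i,a}v_{i,b}-mR_{i,m}v_{i,m}+\sum_jq_{ji}(m)v_{j,m}\qquad(m<\infty),\\ \dot M_i&=\sum_{m<\infty}\sum_jq_{ji}(m)v_{j,m}.\end{aligned}\tag{2}$$
A solution is a continuous path in $\mathcal P$ satisfying the time-integrated equations. Let $V^N_t(i,m)=m\eta_t(i,m)/N$.

**Theorem 3.** *Assume (H).*

(a) *For every initial state in $\mathcal P$, system (2) has exactly one solution on every interval $[0,T]$.*

(b) *Let $V$ be the process which starts at $v_0\in\mathcal P$ and follows (2), except that at rate $q_{ij}(\infty)$ the whole gel at $i$ moves to $j$ and joins the gel there. If the initial states are deterministic and $V^N_0\to v_0$, then the processes can be coupled so that $\sup_{t\le T}d(V^N_t,V_t)\to0$ in probability.*

For the model of [SW], the first line of (2) is their equation (12). The gel growth law in their equation (13) is derived in Section 5. So $V$ is the limit they conjectured. When all $q_{ij}(\infty)$ vanish, the gel is immobile as in [W], and the limit is deterministic.

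**Theorem 4.** *Consider the model of [SW] with $\kappa>0$ and initial monomer fractions $p_0>p_1\ge0$. In the solution of (2), both gels vanish for $t<t_{\rm gel}$ and both are positive for all $t>t_{\rm gel}$. As $\tau\downarrow0$,*
$$g_1(t_{\rm gel}+\tau)=\exp\Big(-\frac{1+o(1)}{\kappa\tau}\Big).$$

This solution equals $V$ until a gel first jumps. Its induced gel reaches the level $N^{-a}$ after a time asymptotic to $1/(a\kappa\log N)$. This agrees with the logarithmic delay predicted in [SW], although we do not prove a finite-$N$ statement about that delay.

The kernels $m^\alpha n^\beta+m^\beta n^\alpha$ with $\alpha<\beta<1$ are not PSD. We do not settle post-gelation uniqueness for them.

### 1.4 Methods

Gelation destroys the balance law for the mass, but not the balance law for the *number* of particles. The proof of Theorem 1(a) uses only the latter, together with concavity of the geometric mean. The coagulation terms then combine into two squares, so no Gronwall argument is needed.

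Theorem 2 uses Yau's relative entropy method [Ya]. Positivity of the interaction plays a role like that in modulated energy arguments [Se]. Entropy functionals for the constant kernel appear in [LM], and Mercer kernels appear in spatial coagulation in [KM]. Lemma 7 is a variant of estimates in [J, FL]. Theorem 3(a) is a log-Lipschitz uniqueness argument in the spirit of Osgood and Yudovich.

## 2. Proof of Theorem 1

For $0<\varepsilon<1$ and $z=(z_1,z_2)\in[0,\infty)^2$ let
$$\Phi(z)=\sqrt{(z_1+\varepsilon z_2)(z_2+\varepsilon z_1)} .$$
Put $\xi(z)=\nabla\Phi(z)$ for $z\ne0$, and $\xi(0)=\nabla\Phi(1,1)$. The components of $\xi$ are non-negative and bounded by a constant $C_\varepsilon$. Since $\Phi$ is concave and homogeneous of degree one,
$$\Phi(z')\le\xi(z)\cdot z'\quad\text{for all }z,z',\qquad\text{with equality if }z'=z. \tag{3}$$
So $\Phi$ is the infimum of countably many linear functions. If $\mathcal T$ is a positive, integral-preserving linear map between $L^1$ spaces, it follows that $\mathcal T\Phi(u,v)\le\Phi(\mathcal Tu,\mathcal Tv)$, and hence
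$$\int\Phi(u,v)\le\int\Phi(\mathcal Tu,\mathcal Tv)\qquad(u,v\ge0). \tag{4}$$
Letting $\varepsilon\to0$ gives the same inequality for $\sqrt{uv}$.

**Lemma 5.** *Let $u,v:[0,T]\to L^1_+$ satisfy*
$$u_t=P_tu_0+\int_0^tP_{t-s}(F_s-R_su_s)\,ds,\qquad v_t=P_tv_0+\int_0^tP_{t-s}(\tilde F_s-\tilde R_sv_s)\,ds,$$
*where $F,\tilde F,R,\tilde R\ge0$. Assume that $F$, $\tilde F$ and $(R+\tilde R)(u+v)$ are integrable over time, position and mass. Then*
$$\int\sqrt{u_tv_t}\ \ge\int\sqrt{u_0v_0}+\int_0^t\!\!\int\Big[\sqrt{F\tilde F}-\tfrac12(R+\tilde R)\sqrt{uv}\Big]\,ds .$$

*Proof.* Write $U=(u,v)$, $f=(F-Ru,\tilde F-\tilde Rv)$ and $I(t)=\int\Phi(U_t)$. For $s<t$, (4) and (3) give
$$I(s)\le\int\Phi(P_{t-s}U_s)\le\int\xi(U_t)\cdot P_{t-s}U_s=I(t)-\int_s^t\!\!\int\xi(U_t)\cdot P_{t-r}f_r\,dr. \tag{5}$$
Hence $I(t)+C_\varepsilon\int_0^t\|f_r\|_1dr$ is non-decreasing. So $I$ is differentiable almost everywhere and $I(t)-I(0)\ge\int_0^tI'$.

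Let $t$ be a Lebesgue point of $f$. By strong continuity, $(t-s)^{-1}\int_s^tP_{t-r}f_r\,dr\to f_t$ in $L^1$ as $s\uparrow t$. Thus (5) and (3) give, for almost every $t$,
$$I'(t)\ge\int\xi(U_t)\cdot f_t\ge\int\Big[\sqrt{F\tilde F}-R\,u\,\xi_1(U)-\tilde R\,v\,\xi_2(U)\Big].$$
The functions $u\xi_1(U)$ and $v\xi_2(U)$ are non-negative, and their sum is $\Phi(U)\le u+v$. Each tends pointwise to $\frac12\sqrt{uv}$ as $\varepsilon\to0$. Integrate in time and use dominated convergence. ∎

Now let $c,\tilde c$ solve (1) with absorption rates $b,\tilde b$. We apply Lemma 5 with $F=G(c)$ and $R=Kc+b$, and likewise for $\tilde c$. We first check that the cross terms are integrable.

Positive semidefiniteness passes from finite sums to integrals. To see this, restrict to $\{m:K(m,m)\le A\}$, where $K$ is bounded, and average the finite inequality over large independent samples. Letting $A\to\infty$ gives, in case (a),
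$$2\mathcal K(c,\tilde c)\le\mathcal K(c,c)+\mathcal K(\tilde c,\tilde c).$$
So the cross terms are integrable, and $\mathcal K(c-\tilde c,c-\tilde c)\ge0$.

In case (b) the same holds for $K_0$. Moreover $\int(Kc+b)c\ge M\int\ell c$, so $\int\ell c$ and $\int\ell\tilde c$ are integrable in time. The remaining cross terms are bounded by a multiple of $M\int\ell(c+\tilde c)$.

Put
$$h=\sqrt{c\tilde c},\qquad \bar c=\tfrac12(c+\tilde c),\qquad \delta=c-\tilde c,\qquad D=\int c+\int\tilde c-2\int h .$$
Apply (4) to the push-forward under $(m,n)\mapsto m+n$. This gives
$$\int\sqrt{G(c)G(\tilde c)}\ge\tfrac12\mathcal K(h,h).$$
Lemma 5 therefore yields
$$\int h_t-\int h_0\ge\int_0^t\Big[\tfrac12\mathcal K(h,h)-\mathcal K(h,\bar c)-\tfrac12\int(b+\tilde b)h\Big]ds .$$
Integrating (1) gives the number balance
$$\int c_t-\int c_0=-\int_0^t\Big[\tfrac12\mathcal K(c,c)+\int bc\Big]ds,$$
and likewise for $\tilde c$. We combine these using the identities
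$$\tfrac12\mathcal K(c,c)+\tfrac12\mathcal K(\tilde c,\tilde c)=\mathcal K(\bar c,\bar c)+\tfrac14\mathcal K(\delta,\delta),\qquad bc+\tilde b\tilde c=(b+\tilde b)\bar c+\tfrac12(b-\tilde b)\delta .$$
The result is
$$D_t-D_0\le-\int_0^t\Big[\mathcal K(\bar c-h,\bar c-h)+\int(b+\tilde b)(\bar c-h)+\tfrac14\mathcal K(\delta,\delta)+\tfrac12\int(b-\tilde b)\delta\Big]ds. \tag{6}$$
The first two terms in the bracket are non-negative because $h\le\bar c$. With $b=\tilde b=0$ this proves (a).

In case (b) we have $b-\tilde b=-\ell\int m\delta$, and
$$\mathcal K(\delta,\delta)=\mathcal K_0(\delta,\delta)+2\Big(\int\ell\delta\Big)\Big(\int m\delta\Big).$$
The last two terms in the bracket of (6) thus add up to $\frac14\mathcal K_0(\delta,\delta)\ge0$. Hence $D_t\le D_0=0$. ∎

## 3. Proof of Theorem 2

### 3.1 Existence

Since $K(m,n)^2\le K(m,m)K(n,n)$, we have $K(m,n)\le Cmn$, and $K(m,n)/n\to0$ for fixed $m$. Existence for initial data of finite mass is then standard, and we recall the argument.

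Solve the equation with kernel $K1_{m,n\le L}$. The mass is bounded, so each coordinate is Lipschitz in time, uniformly in $L$. The tails $\sum_{n>A}K(m,n)c(i,n)$ are at most $C\sup_{n>A}K(m,n)/n$. Hence a subsequential limit solves the equation coordinatewise, and its coordinates are $C^1$.

By Remark 1 the limit is a solution in our sense, and by Theorem 1 it is unique. The equation shows that $\sum_i\sum_{m\le L}mc_t(i,m)$ is non-increasing for each $L$. So the mass is non-increasing.

### 3.2 The entropy inequality

For a solution $c$ and a configuration $\eta$, write $z=(i,m)$ and
$$\pi_t(\eta)=e^{-N\|c_t\|_1}\prod_z\frac{(Nc_t(z))^{\eta(z)}}{\eta(z)!}.$$
Let $\mu_t$ be the law of $\eta_t$, and let $H(t)=\sum_\eta\mu_t(\eta)\log(\mu_t(\eta)/\pi_t(\eta))$. This is a finite sum.

**Proposition 6.** *If $c_0$ is everywhere positive and has finite mass, then*
$$H(t)+\frac N2\,\mathbb E\int_0^t\mathcal K\Big(\frac{\eta_s}N-c_s,\frac{\eta_s}N-c_s\Big)ds\le H(0)+\frac1{2N}\,\mathbb E\int_0^t\sum_{i,m}K(m,m)\eta_s(i,m)\,ds .$$

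*Proof.* Each coordinate of $c$ has a bounded loss rate, so $c_t>0$. For $t>0$ the support of $\mu_t$ is the fixed set $\Omega$ of reachable states. Thus $H$ is continuous, and locally absolutely continuous on $(0,\infty)$.

Let $r(\eta,\eta')$ be the transition rates and put $\psi=\mu_t/\pi_t$. Using $\log x\le x-1$,
$$\begin{aligned}H'&=\sum_{\eta\in\Omega}\sum_{\eta'}\mu_t(\eta)r(\eta,\eta')\log\frac{\psi(\eta')}{\psi(\eta)}-\mathbb E\,\partial_t\log\pi_t\\ &\le\sum_\eta\mu_t(\eta)\Big[\sum_{\eta'}\frac{\pi_t(\eta')r(\eta',\eta)}{\pi_t(\eta)}-\sum_{\eta'}r(\eta,\eta')-\partial_t\log\pi_t(\eta)\Big].\end{aligned}\tag{7}$$

We evaluate the first sum in the bracket. Suppose $\eta$ arises from $\eta'$ by a merger of masses $a,b$ at site $i$. The corresponding term is
$$\eta(i,a+b)\,\frac{K(a,b)c(i,a)c(i,b)}{c(i,a+b)},$$
with an extra factor $\frac12$ if $a=b$. If $\eta$ arises by a jump of a mass $m$ from $j$ to $i$, the term is $\eta(i,m)q_{ji}(m)c(j,m)/c(i,m)$. So the first sum minus the second equals
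$$\sum_z\eta(z)\frac{(G(c)+Qc)(z)}{c(z)}-\frac1{2N}\Big[\mathcal K(\eta,\eta)-\sum_{i,m}K(m,m)\eta(i,m)\Big].$$
The equation for $c$ and the number balance give
$$\partial_t\log\pi_t(\eta)=\frac N2\mathcal K(c,c)+\sum_z\eta(z)\frac{(G(c)+Qc)(z)}{c(z)}-\mathcal K(\eta,c).$$
The bracket in (7) therefore equals
$$-\frac N2\mathcal K\Big(\frac\eta N-c,\frac\eta N-c\Big)+\frac1{2N}\sum_{i,m}K(m,m)\eta(i,m).$$
Integrating in time proves the claim. ∎

*Proof of (b).* Apply Proposition 6 to the solution with initial data $c^N_0+\varepsilon2^{-m}$. Drop the non-negative $\mathcal K$ term. Since the total mass is $N$, the last term is at most $\frac t2\max_{m\le N}K(m,m)/m$.

Now let $\varepsilon\to0$. By Theorem 1 the solutions converge in $\ell^1$ to $c^N_t$, so the Poisson weights converge. Also
$$H(0)\to\sum_i\log\frac{e^{N_i}N_i!}{N_i^{N_i}}\le|S|\big(1+\tfrac12\log N\big).$$
This proves the entropy bound.

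Let $Z=\langle f,\eta-Nc^N_t\rangle$ and $0<\theta\le1$. Under the Poisson law, $e^{\theta|Z|}$ has mean at most $2e^{N\theta^2}$. The variational inequality for relative entropy gives
$$\theta\,\mathbb E|Z|\le e_N+\log2+N\theta^2\le2e_N+N\theta^2 .$$
Take $\theta=\sqrt{e_N/N}$. If this exceeds $1$, the claim is trivial because $|Z|\le2N$.

*Proof of (a).* We have $e_N=o(N)$, and $c^N_t\to c_t$ in $\ell^1$ by Theorem 1. Both $\eta_t/N$ and $c_t$ give weight at most $1/L$ to $\{m\ge L\}$. So (b) gives convergence in $\ell^1$ at each fixed time.

The process $\eta_t/N$ makes jumps of norm at most $3/N$, at total rate at most $CN$, and $c$ is continuous in $\ell^1$. A fine time grid then gives uniform convergence.

### 3.3 One giant particle per site

At each occupied site, call one largest particle the *leader*. Let $Y_L(t)$ be $N^{-1}$ times the total mass of the non-leaders of mass at least $L$.

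**Lemma 7.** *Let $K$ be any kernel with $K(m,n)\ge a\min(m,n)^\gamma$, where $a>0$ and $\gamma>1$. For every $N$ and every initial configuration,*
$$\mathbb E\int_0^\infty Y_L(t)^2\,dt\le C(a,\gamma,|S|)\,L^{1-\gamma}.$$

*Proof.* Fix $A\ge1$. The sum of $\min(m,A)$ over all particles is at most $N$ and never increases. It drops by $A$ whenever two particles of mass at least $A$ merge. So there are at most $N/A$ such mergers.

Let $n_i(A)$ be the number of non-leaders at $i$ of mass at least $A$. Counting the leader as well, such mergers occur at $i$ at rate at least $aA^\gamma n_i(A)^2/(2N)$. Hence
$$\mathbb E\int_0^\infty\Big(\frac{A\,n_i(A)}N\Big)^2dt\le\frac2a A^{1-\gamma}.$$
Finally, $Y_L\le\sum_i\sum_{A=L,2L,4L,\dots}2An_i(A)/N$. Minkowski's inequality finishes the proof. ∎

*Proof of Theorem 2(c).* We have
$$\Big|\frac1N\sum_i\Lambda_i(t)-\Big(1-\frac1N\sum_i\sum_{m<L}m\eta_t(i,m)\Big)\Big|\le Y_L(t)+\frac{|S|L}N .$$
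Integrate in time and take expectations. Let $N\to\infty$ using (a), and then let $L\to\infty$ using Lemma 7. This proves the first claim.

For one site, $\Lambda$ is non-decreasing in time. Convergence in $L^1(dt)$ therefore implies convergence at the continuity points of $g$. ∎

## 4. Proof of Theorem 3

### 4.1 A logarithmic estimate

Let $v$ solve (2) on $[0,T]$, and let $k_0=\min k>0$. For $\theta>0$ put
$$w_i(t,\theta)=\sum_{m<\infty}(1-e^{-m\theta})v_{i,m},\qquad \phi_i=g_i+w_i=M_i-\sum_{m<\infty}e^{-m\theta}v_{i,m}.$$
A prime on $\phi_i$ denotes $\partial_\theta$. We have $0\le\theta\phi_i'\le w_i\le\phi_i\le1$. Also $w_i$ is non-decreasing in $\theta$, and $w_i/\theta$ is non-increasing.

From (2), for almost every $t$,
$$\partial_t\phi_i=\sum_{m<\infty}\sum_{n\le\infty}k(m,n)\,me^{-m\theta}(1-e^{-n\theta})v_{i,m}v_{i,n}+\sum_{m<\infty}\sum_jq_{ji}(m)(1-e^{-m\theta})v_{j,m}. \tag{8}$$
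Thus $\partial_t\phi_i\ge k_0\phi_i\phi_i'-\bar q\phi_i$. Since $\theta\phi_i'\le\phi_i$, it follows that
$$\partial_t\log(\phi_i+\theta)\ge k_0(\phi_i'-1)-\bar q .$$
Therefore
$$\int_0^T\phi_i'\,dt\le T(1+\bar q/k_0)+k_0^{-1}\log(1+1/\theta).$$
Integrating in $\theta$ gives
$$\int_0^Tw_i(t,\theta)\,dt\le\theta\big(C_T+k_0^{-1}\log(1/\theta)\big),\qquad0<\theta\le1. \tag{9}$$
This holds however many gelation events occur in $[0,T]$.

### 4.2 Uniqueness

Let $v,\tilde v$ be solutions with the same initial state. Put
$$\Theta(t)=\int_0^t\sup_{i,m}|R_{i,m}-\tilde R_{i,m}|\,ds,\qquad W=\sum_i(w_i+\tilde w_i).$$
The functions $e^{-m\Theta}v_{i,m}$ satisfy the first line of (2), with $R_{i,m}$ replaced by $R_{i,m}+\dot\Theta\ge\tilde R_{i,m}$.

We claim that $\tilde v_{i,m}\ge e^{-m\Theta}v_{i,m}$. If this holds for all smaller masses, the difference $y_i=\tilde v_{i,m}-e^{-m\Theta}v_{i,m}$ satisfies
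$$\dot y_i\ge-m\tilde R_{i,m}y_i+\sum_jq_{ji}(m)y_j,\qquad y_i(0)=0 .$$
The off-diagonal coefficients are non-negative, so $y\ge0$. The claim follows by induction on $m$. By symmetry,
$$|v_{i,m}-\tilde v_{i,m}|\le(1-e^{-m\Theta})(v_{i,m}+\tilde v_{i,m}). \tag{10}$$
Since $\Theta$ is non-decreasing, the second line of (2) then gives
$$|M_i-\tilde M_i|(t)\le\bar q\int_0^TW(s,\Theta(t))\,ds. \tag{11}$$
By (9) there is $C_1>0$ such that $\int_0^TW(s,\theta)\,ds\le C_1\theta\log(1/\theta)$ for $\theta\le\frac12$.

Now write
$$R_{i,m}=k(m,\infty)M_i+\sum_{n<\infty}\big(k(m,n)-k(m,\infty)\big)v_{i,n}.$$
By uniform continuity there is $n_0$ such that $|k(m,n)-k(m,\infty)|\le1/(4C_1)$ for all $m$ and all $n>n_0$. By (10), $\sum_{n\le n_0}|v_{i,n}-\tilde v_{i,n}|\le2n_0\Theta$. So (10) and (11) give, as long as $\Theta\le\frac12$,
$$\dot\Theta\le C_2\,\Theta\log\frac1\Theta+\frac{W(t,\Theta)}{4C_1}. \tag{12}$$

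Suppose that $\Theta(T)>0$. For small $\delta$, let $s_\delta<t_\delta$ be the first times at which $\Theta$ equals $\delta^2$ and $\delta$. Between these times, $W(t,\Theta)/\Theta\le W(t,\delta^2)/\delta^2$. Divide (12) by $\Theta$ and integrate over $[s_\delta,t_\delta]$:
$$\log\frac1\delta\le2C_2(t_\delta-s_\delta)\log\frac1\delta+\frac12\log\frac1\delta .$$
Thus $t_\delta-s_\delta\ge1/(4C_2)$. But as $\delta\to0$, both times tend to $\sup\{t:\Theta(t)=0\}$. This is a contradiction.

Hence $\Theta\equiv0$, and $v=\tilde v$ by (10) and (11).

### 4.3 Existence and convergence

**Coupling.** For $i\ne j$ take independent Poisson processes $\mathcal N_{ij}$ of unit intensity on $[0,T]\times[0,\bar q]$, the same for all $N$. Call their points *rings*.

At a ring $(\tau,u)$ of $\mathcal N_{ij}$, the leader at $i$ jumps to $j$ if $u\le q_{ij}(\Lambda_i(\tau-))$. All other transitions use independent clocks. In the limit process, the gel at $i$ moves to $j$ if $u\le q_{ij}(\infty)$.

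Lemma 7 applies with $\gamma=2$. The rings have constant intensity, so the compensation formula gives
$$\mathbb E\,\mathcal Y_L\le CL^{-1/2},\qquad\text{where}\quad\mathcal Y_L=\int_0^TY_L\,dt+\sum_{\text{rings}}Y_L(\tau-).$$
Hence $\Gamma_N=\sum_{L=1,2,4,\dots}L^{1/4}\mathcal Y_L$ satisfies $\sup_N\mathbb E\Gamma_N<\infty$.

**Approximate equations.** Fix $m<\infty$. The coordinate $V^N(i,m)$ satisfies the integrated first line of (2) up to an error. This error is a deterministically bounded $O(1/N)$ term, arising because a particle cannot merge with itself, plus a martingale with jumps $O(m/N)$ occurring at rate $O(N)$. It tends to zero in probability, uniformly on $[0,T]$.

For the site masses we have, for every $L$,
$$M_i^N(t)=M_i^N(0)+\int_0^t\sum_j\sum_{m<L}q_{ji}(m)V^N_s(j,m)\,ds+J_i^N(t)+\mathcal M_i^N(t)+O\Big(\mathcal Y_L+\frac LN\Big). \tag{13}$$
Here $J_i^N$ is the net rescaled mass brought to $i$ by leaders, and $\mathcal M^N_i$ is the martingale of the jumps of non-leaders. The integral and the $O(\cdot)$ term together form the compensator of those jumps, which is $\bar q$-Lipschitz in time. By Doob's inequality,
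$$\mathbb E\sup_{t\le T}|\mathcal M_i^N|^2\le4\bar q\,\mathbb E\int_0^T\sum_{\text{non-leaders}}\Big(\frac mN\Big)^2dt\le C\Big(\frac LN+L^{-1/2}\Big).$$
Since $L$ is arbitrary, this martingale also tends to zero.

**Identification of limits.** Given any subsequence, pass to a further one along which the coordinate errors and the martingales $\mathcal M_i^N$ all tend to zero uniformly, almost surely. Fix such an outcome. We may assume that there are finitely many rings, at distinct times, and that no mark $u$ equals the corresponding $q_{ij}(\infty)$.

Take any sequence of these $N$ along which $\Gamma_N\le B<\infty$. Then $\mathcal Y_L\le BL^{-1/4}$ for dyadic $L$. Each coordinate of $V^N$ is the sum of a uniformly Lipschitz function, a vanishing error, and bounded jumps at the rings. By Arzelà–Ascoli, a subsequence converges uniformly to a path $v$ in $\mathcal P$ which is continuous between rings.

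The right side of the first line of (2) is continuous on $\mathcal P$, so $v$ satisfies that line. Letting $N\to\infty$ and then $L\to\infty$ in (13) gives the second line between rings.

At a ring $(\tau,u)$ of $\mathcal N_{ij}$ we have
$$\Big|\frac{\Lambda_i(\tau-)}N-V^N_{\tau-}(\{i\}\times[L,\infty])\Big|\le BL^{-1/4}+\frac LN .$$
Hence $\Lambda_i(\tau-)/N\to g_i(\tau-)$. If this limit is positive, then $q_{ij}(\Lambda_i(\tau-))\to q_{ij}(\infty)$, and for large $N$ the leader jumps exactly when $u\le q_{ij}(\infty)$. If it is zero, the ring has no effect in the limit. So $v$ obeys the rules defining $V$.

**Existence.** Every $v_0\in\mathcal P$ is a limit of states $V_0^N$. Indeed, round down the particle numbers for masses below a slowly growing cutoff, and put the remaining mass into one particle per site. By Fatou's lemma, $\liminf\Gamma_N<\infty$ almost surely along the chosen subsequence, so a limit path $v$ exists. With positive probability there is no ring, and then $v$ solves (2) on $[0,T]$. Together with Section 4.2, this proves (a).

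**Convergence.** By uniqueness between consecutive rings, every limit path above equals $V$. So along the chosen subsequence, for each $B$,
$$1_{\{\Gamma_N\le B\}}\sup_{t\le T}d(V^N_t,V_t)\to0\quad\text{almost surely}.$$
Since $\mathbb P(\Gamma_N>B)\le C/B$ and the first subsequence was arbitrary, (b) follows. ∎

## 5. Proof of Theorem 4

In the model of [SW], equation (8) reads
$$\partial_t\phi_i=\phi_i\phi_i'+\kappa(w_{1-i}-w_i). \tag{14}$$
As $\theta\downarrow0$, we have $w_i\to0$ boundedly and $\phi_i'\uparrow\sigma_i:=\sum_{m<\infty}mv_{i,m}$. Integrating (14) in time therefore shows that $g_i$ is non-decreasing. If $g_i(s)>0$, we may divide by $\phi_i$ before integrating, and obtain
$$g_i(t)=g_i(s)\exp\int_s^t\sigma_i(r)\,dr\qquad(t\ge s).$$
This is the growth law $\dot g_i=g_i\sigma_i$ of [SW, (13)].

Write $t_*=t_{\rm gel}$. We use the following results of [SW, Theorems 2–4 and Section 6.3]. On $[0,t_*)$ there is a solution of (2) with no gel, which by uniqueness is ours. As $\delta\downarrow0$,
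$$\sigma_0(t_*-\delta)\sim1/\delta,\qquad\sigma_1(t_*-\delta)\sim\kappa\log(1/\delta). \tag{15}$$
Moreover, the truncations of $\chi=\sum_{i,m}m^2v_{i,m}$ obey $\dot\chi\le3\max(\sigma_0,\sigma_1)\chi$. With (15) this gives $\chi(t_*-\delta)\le\delta^{-4}$ for small $\delta$.

**Characteristics.** Starting from $\vartheta(s)=\theta>0$, solve $\dot\vartheta(r)=-\phi_i(r,\vartheta(r))$ as long as $\vartheta>0$. By (14), the function $y(r)=\phi_i(r,\vartheta(r))$ satisfies $\dot y=\kappa(w_{1-i}-w_i)$. This has two consequences.

**(A)** *If $(t-s)e^{-\kappa(t-s)}\phi_i(s,\theta)>\theta$, then $g_i(t)\ge\theta/(t-s)$.*

Indeed, $\dot y\ge-\kappa y$, so $y\ge e^{-\kappa(t-s)}\phi_i(s,\theta)>\theta/(t-s)$ up to time $t$. Hence $\vartheta$ reaches $0$ at some time $r\le t$. Since $\phi_i$ is monotone in its second variable and continuous in time, $\phi_i(r,\theta')\ge\theta/(t-s)$ for every $\theta'>0$. Thus $g_i(t)\ge g_i(r)\ge\theta/(t-s)$.

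**(B)** *Let $s<t_*$, $s\le t\le T:=t_*+1$ and $\theta\le1$. Put $A=\sigma_1(s)+\kappa(C_T+\log(1/\theta))$. If $(t-s)A<1$, then*
$$g_1(t)\le\phi_1\big(t,(1-(t-s)A)\theta\big)\le A\theta .$$

Indeed, (9) with $k_0=1$ gives $y\le\sigma_1(s)\theta+\kappa\int_0^Tw_0(r,\theta)\,dr\le A\theta$. Therefore $\vartheta(t)\ge(1-(t-s)A)\theta>0$, and the claim follows by monotonicity.

**The gel at site 0.** Take $s=t_*-\delta$, $t=t_*+\delta$ and $\theta=\delta^4$. Then
$$\phi_0(s,\theta)\ge\sigma_0(s)\theta-\tfrac12\chi(s)\theta^2\ge(1-o(1))\delta^3 .$$
So (A) applies, and for small $\delta$,
$$g_0(t_*+\delta)\ge\delta^3/2. \tag{16}$$

**Upper bound at site 1.** Fix $\varepsilon\in(0,1)$. Take $s=t_*-\tau^2$, $t=t_*+\tau$ and $\theta=\exp(-(1-\varepsilon)/(\kappa\tau))$. By (15), $A=(1-\varepsilon+o(1))/\tau$. So (B) gives $g_1(t_*+\tau)\le\theta/\tau$ for small $\tau$.

**Lower bound at site 1.** Now take $\theta=\exp(-(1+\varepsilon)/(\kappa\tau))$, $s=t_*-\tau^2$ and $s'=t_*+\tau^2$.

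Apply (B) with $2\theta$ in place of $\theta$. Then $A=O(1/\tau)$, so $(r-s)A\le\frac12$ for $r\in[s,s']$. Hence $\phi_1(r,\theta)=O(\theta/\tau)$ on this interval. Also, by (14), $\phi_0(r,\theta)\ge e^{-\kappa r}p_0(1-e^{-\theta})$. On $[s,s']$ we therefore have
$$\partial_t\log\phi_0\le\phi_0'+\kappa\frac{\phi_1}{\phi_0}\le\frac{w_0}\theta+O(1/\tau).$$
Integrate this, using $\phi_0(s,\theta)\le\sigma_0(s)\theta$ and, by (16), $\phi_0(s',\theta)\ge\tau^6/2$:
$$\frac1\theta\int_s^{s'}w_0(r,\theta)\,dr\ge\log\frac{\tau^6}{2\sigma_0(s)\theta}-O(\tau)=\frac{1+\varepsilon-o(1)}{\kappa\tau}.$$
By (14), $\partial_t\phi_1\ge\kappa w_0-\kappa\phi_1$. Hence
$$\phi_1(s',\theta)\ge(1+\varepsilon-o(1))\,\theta/\tau .$$
Now (A), applied between the times $s'$ and $t_*+\tau$, gives $g_1(t_*+\tau)\ge\theta$ for small $\tau$.

Since $\varepsilon$ is arbitrary, the two bounds prove the stated asymptotics. Both gels are non-decreasing, so they are positive for all $t>t_*$. ∎
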